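\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm-}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}
\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\cL{\mathcal L}
\newcommand\cF{\mathcal F}
\newcommand\BUC{\mathrm{BUC}}
\newcommand\Imm{\operatorname{Im}}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\norm[1]{\lVert #1\rVert}
\newcommand\pair[1]{\langle #1\rangle}

\title{Global Strichartz estimates for many body systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove global in time smoothing and Strichartz estimates for the Schr\"odinger equation of any number of particles in dimension at least three. The interactions may be arbitrarily large, need only decay faster than the inverse square of the distance, and may bind. A solution splits into a finite sum over scattering channels, and each term obeys the estimates of the free equation in its channel. The only spectral hypothesis is the absence of resonances at thresholds, which we show holds for nonnegative potentials and for generic ones. The proof is an induction over the boundary hypersurfaces of the many body compactification.
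\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

Once the center of mass is removed, $N$ particles in $\bbR^d$ move in a vector space $X$ with a distinguished family of subspaces, the collision planes $X_a$, one for each partition $a$ of the particles into clusters. The geometry of this family at infinity is recorded by the many body compactification $\widehat X$, introduced by Vasy \cite{Va} and developed by Kottke \cite{Ko}. It has a boundary hypersurface for each partition into two or more clusters. This hypersurface is a product, one factor giving the directions in which the clusters separate and the other their internal configurations.

The use of such a space is to reduce global questions about the Hamiltonian to questions about its model operators at the boundary. Reductions of this kind have given asymptotic completeness \cite{SS,Gr} and propagation of singularities at fixed energy \cite{Va}. The quantitative theory of the evolution is much less developed. For two particles, global smoothing and Strichartz estimates hold if the potential decays faster than $|x|^{-2}$ and zero is neither an eigenvalue nor a resonance \cite{RS}. For general $N$ they have been available, as far as we know, only for weak or repulsive interactions, which do not bind.

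In this paper we prove these estimates for every $N$, for interactions of any size, and at all energies. Fix $d\geq 3$ and $s>1$, and let
\begin{equation}\label{E:H}
H=-\Delta+\sum_{|C|\geq 2}V_C(x^C),\qquad
|\partial^\gamma V_C(x^C)|\leq c_\gamma\pair{x^C}^{-2s-|\gamma|}\quad\text{for all }\gamma .
\end{equation}
Here $C$ runs over sets of particles, $x^C$ denotes the relative positions within $C$, and $V_C$ is real. Pair interactions are the case $V_C=0$ for $|C|>2$. We call $H$ \emph{regular} if neither it nor any of its subsystems has a resonance at a threshold (Definition~\ref{D:regular}). For $N=2$ this is the usual condition at zero energy.

A \emph{channel} $\alpha$ consists of a partition $a$ into at least two clusters and a product $\phi_\alpha$ of bound states of these clusters, taken from fixed orthonormal bases. The centers of mass $y_A$, $A\in a$, of the clusters range over $X_\alpha=X_a$, which has dimension $n_\alpha=d(\#a-1)$.

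\begin{thm-}[Theorems~\ref{T:main} and \ref{T:positive}]
Let $H$ be regular.
\begin{enumerate}[\normalfont (i)]
\item There are finitely many channels, and there are bounded maps $L_\alpha:L^2(X)\to L^2(X_\alpha)$ such that $\psi=\sum_\alpha\phi_\alpha\otimes L_\alpha\psi$ for every $\psi$.
\item If $\psi$ is orthogonal to the eigenfunctions of $H$, then $v_\alpha(t)=L_\alpha e^{-itH}\psi$ satisfies
\[
\norm{\pair{y_A-y_B}^{-s}v_\alpha}_{L^2(\bbR\times X_\alpha)}
+\norm{v_\alpha}_{L^q(\bbR;L^r(X_\alpha))}\lesssim\norm\psi
\]
for any two clusters $A\neq B$ of $\alpha$, whenever $2<q\leq\infty$ and $2/q+n_\alpha/r=n_\alpha/2$.
\item If $H\geq-\epsilon\Delta$ for some $\epsilon>0$, in particular if all $V_C\geq0$, then $H$ is automatically regular, and $e^{-itH}$ itself satisfies the free estimates on $X$ with $q>2$.
\end{enumerate}
\end{thm-}

Some condition at thresholds is needed already for $N=2$, where a resonance at zero slows the local decay \cite{JK}. Our second result shows that regularity is a Fredholm condition, and that it fails only exceptionally. This includes thresholds embedded in the continuous spectrum and thresholds at which any number of clusters separate.

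\begin{thm-}[Theorem~\ref{T:thresholds}]
Suppose that all proper subsystems of $H$ are regular.
\begin{enumerate}[\normalfont (i)]
\item At each real $\lambda$, either $\pair x^{-s}(H-z)^{-1}\pair x^{-s}$ extends norm continuously from $\Imm z>0$ to the real points near $\lambda$, or its norm tends to infinity as $z\to\lambda$.
\item The operator $H+\kappa\pair x^{-2s}$ is regular for all $\kappa$ outside a discrete subset of $\bbR$.
\end{enumerate}
Consequently every system \eqref{E:H} can be made regular by arbitrarily small changes of the $V_C$.
\end{thm-}

Smoothing estimates were proved by Iorio and O'Carroll \cite{IO} for small potentials and by Lavine \cite{La} for repulsive ones, and Strichartz estimates for small potentials are due to Hong \cite{Ho}. Bound states have been treated in the charge transfer model \cite{RSS}, where all particles but one follow prescribed lines. Resolvent estimates with weights along the collision planes also underlie the stationary theory of Faddeev \cite{Fa}, Ginibre and Moulin \cite{GM}, Hagedorn \cite{Ha} and Sigal \cite{Si}. Those works use integral equations which may have spurious solutions; see the discussion in \cite{Sk}.

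The difficulty for $N\geq4$ is that two disjoint pairs may collide at widely separated times, so that the propagator between different collision planes need not decay. We use a different source of decay. When a cluster breaks up, its fragments spread, and they are unlikely to meet an outside particle much later \emph{whatever the outside particles do} (Proposition~\ref{P:key}). Up to a small error, only encounters soon after the breakup matter, and in these a larger cluster is together. This moves the estimate from one hypersurface of $\widehat X$ to the next, until it arrives in the interior, where the error is compact. The compactification organizes the induction, but no result about blow-up is needed.

Several ingredients are borrowed. Enlarging a cluster one step at a time is the idea behind the Faddeev--Yakubovsky equations. The treatment of disjoint pairs in Lemma~\ref{L:free} is that of \cite{IO}, and the passage from smoothing to Strichartz estimates is that of \cite{RS}. We do not obtain the endpoint $q=2$ or an $L^1\to L^\infty$ bound, and our genericity statement requires that forces among more than two particles be allowed.

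\medskip
The paper is arranged as follows. In \S\ref{S:channels} we decompose a function according to channels. In \S\ref{S:model} we estimate the model operators, and in \S\ref{S:faces} we assemble the estimates. Thresholds are treated in \S\ref{S:thresholds} and the evolution in \S\ref{S:evolution}. Finally, \S\ref{S:appl} applies the results to systems which do not bind.

\section{Linear systems and channels}\label{S:channels}

Let $M=\{1,\ldots,N\}$, and give $(\bbR^d)^M$ the norm $|x|^2=\sum 2m_i|x_i|^2$, where $m_i>0$ are the masses. For $C\subset M$ put
\[
X^C=\Big\{x: x_i=0\text{ for }i\notin C,\ \sum m_ix_i=0\Big\},\qquad X=X^M .
\]
For a partition $a$ of $M$ let $X^a=\bigoplus_{C\in a}X^C$. Let $x^a$ be the orthogonal projection of $x$ to $X^a$, and let $X_a=X\ominus X^a$.

We write $a\leq b$ if $a$ refines $b$, and $a\vee b$ for the least upper bound. The finest and coarsest partitions are denoted by $0$ and $1$, and $a$ is \emph{proper} if $a\neq1$. Since $X_a\cap X_b=X_{a\vee b}$, the $X_a$ form a linear system in the sense of \cite{Ko}. A subset $C$ is identified with the partition whose other blocks are singletons; thus $ij\leq a$ means that $i$ and $j$ lie in one block of $a$. For $\emptyset\neq C\subsetneq M$ we put $C^*=\{C,M\setminus C\}$.

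The weights $w_a=\pair{x^a}^{-s}$ and $w=w_1$ satisfy
\begin{equation}\label{E:weights}
w_b\leq w_a\ \text{ if } a\leq b,\qquad w_aw_b\lesssim w_{a\vee b}.
\end{equation}
The model operators are
\[
H_a=-\Delta+\sum_{B\leq a}V_B,\qquad I_a=H-H_a,\qquad R_a(z)=(H_a-z)^{-1},\qquad R(z)=R_1(z).
\]
The same expression as for $H_a$ defines an operator $H^a$ on $L^2(X^a)$. In particular $H^C$ is the Hamiltonian of the subsystem $C$. The \emph{thresholds} of $H$ are the eigenvalues of the $H^a$ with $a$ proper, including the eigenvalue $0$ of $H^0$.

We write $\bbC_+=\{\Imm z>0\}$, and $\BUC$ for operator valued functions on $\bbC_+$ which are bounded and uniformly continuous in norm. Implied constants never depend on $z$, on $t$, or on the function being estimated.

\begin{defn}\label{D:regular}
A number $\lambda\in\bbR$ is a \emph{regular point} of $H$ if
\[
\liminf_{\bbC_+\ni z\to\lambda}\norm{wR(z)w}<\infty .
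\]
A threshold which is not a regular point is a \emph{resonance}. We say that $H$, or $M$, is \emph{regular} if no $H^C$ with $C\subset M$ and $|C|\geq2$ has a resonance.
\end{defn}

We use two standard results, which hold under \eqref{E:H} without any spectral assumption.
\begin{enumerate}[(A)]
\item Eigenvalues which are not thresholds have finite multiplicity and accumulate only at thresholds \cite{Mo,PSS}. Their eigenfunctions decay exponentially, and so are Schwartz by elliptic regularity. There are no positive eigenvalues \cite{FH}.
\item If $\lambda$ is not a threshold, then $wR(z)(1-\mathbf 1_{\{\lambda\}}(H))w$ extends norm continuously from $\bbC_+$ to the real points near $\lambda$. See \cite{Mo,PSS}, and \cite{AHS} for the case that $\lambda$ is an eigenvalue.
\end{enumerate}

Let $P_C$ be the projection onto the span of the eigenfunctions of $H^C$, extended by the identity in the other variables, with $P_C=1$ if $|C|=1$. Put $P_C^\perp=1-P_C$. Our main step is Theorem~\ref{T:resolvent} below, which we prove by induction on $N$.

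\emph{Through the end of \S\ref{S:evolution} we assume that every proper subset of $M$ is regular, and hence, by induction, that Theorem~\ref{T:resolvent} holds for it.}

In particular, for $C\subsetneq M$ the projection $P_C$ on $L^2(X^C)$ has finite rank and a Schwartz kernel, and $H$ has finitely many thresholds. For proper $a$, the projection $P_a=\prod_{C\in a}P_C$ commutes with $H_a$. On its range, $H_a$ is a finite direct sum of copies of $-\Delta_{X_a}$, shifted by constants.

\begin{defn}
For proper $a$, define $\Pi_a$ by downward recursion:
\begin{equation}\label{E:Pi}
\Pi_a=P_a\Big(1-\sum_{b>a}\Pi_b\Big).
\end{equation}
Here and below, the index of $\Pi$ is always a proper partition. For any partition $e$ and $u\in L^2(X)$, put
\[
\theta_e(u)=\sum_{c<e}\norm{w_e\Pi_cu},\qquad \norm u_S=\sum_e\theta_e(u).
\]
\end{defn}

Since $P_0=1$, we have $\sum_a\Pi_a=1$, and so $\norm{wu}\leq\norm u_S$. Substituting this sum into \eqref{E:Pi} gives
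\begin{equation}\label{E:triangular}
\Pi_a=P_a\sum_{b\not>a}\Pi_b,\qquad P_a\sum_{b\not\geq a}\Pi_b=0 .
\end{equation}
One should think of $\Pi_cu$ as the part of $u$ in which the clusters of $c$ are bound. The norm $\norm u_S$ ignores the closeness of particles which are bound together, and measures only collisions between different clusters.

\begin{defn}
A positive continuous function $m$ on $X$ is \emph{temperate} if $m(x)\lesssim m(y)\pair{x-y}^K$ for some $K$. Let $\cL_e$ be the space of operators $T$ such that $mw_e^{-2}Tm^{-1}$ is bounded for every temperate $m$. Let $\cF_e$ be the linear span of the operators
\[
T\Pi_c,\qquad T\in\cL_{e'},\quad e'\geq e,\quad e'\not\leq c .
\]
\end{defn}

Both spaces decrease as $e$ increases. An operator in $\cL_e$ is localized where the clusters of $e$ are together. An operator in $\cF_e$ in addition sees only collisions.

\begin{lem}\label{L:calculus}
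\mbox{}
\begin{enumerate}[\normalfont (i)]
\item $\cL_e\cL_{e'}\subset\cL_{e\vee e'}$ and $\cL_e\cF_{e'}\subset\cF_{e\vee e'}$.
\item $V_B\in\cL_B$, $P_a\in\cL_a$ and $\Pi_a\in\cL_0$.
\item $\norm{w_e\Pi_cu}\lesssim\norm{w_{e\vee c}\Pi_cu}$.
\item If $A\in\cF_e$, then $\norm{w_e^{-1}Au}\lesssim\sum_{e'\geq e}\theta_{e'}(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{E:weights}, since $mw_{e'}^{-2}$ is temperate when $m$ is. In (ii), the claim for $V_B$ is \eqref{E:H}. The kernel of $P_C$ is Schwartz in $(x^C,y^C)$ and relates only points with $x-y\in X^C$. At such points $m(x)/m(y)\lesssim\pair{x^C}^K\pair{y^C}^K$, so $P_C\in\cL_C$. The remaining claims follow from (i).

For (iii), take $m=w_ew_c$ in the condition $P_c\in\cL_c$ to see that $w_eP_cw_{e\vee c}^{-1}$ is bounded. For (iv), write $T\Pi_c=TP_c\Pi_c$ and put $e''=e'\vee c$. Then $e''>c$, $e''\geq e$ and $TP_c\in\cL_{e''}$. Taking $m=w_{e''}$ shows that $w_{e''}^{-1}TP_cw_{e''}^{-1}$ is bounded.
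\end{proof}

For $C\subsetneq M$ with $|C|\geq2$, let $\Lambda_C=\sum_{a\leq C^*}\Pi_a$. This selects the part of $u$ in which no particle of $C$ is bound to one outside $C$. The operators $\Pi_a$ and $\Lambda_C$ preserve the Sobolev space $H^2(X)$, on which we define
\[
W_a=H_a\Pi_a-\Pi_aH,\qquad Y_C=H_{C^*}\Lambda_C-\Lambda_CH .
\]

\begin{lem}\label{L:commutators}
\mbox{}
\begin{enumerate}[\normalfont (i)]
\item $W_a=P_aW_a\in\sum_{e>a}\cF_e$.
\item $Y_C\in\sum_{e\not\leq C^*}\cF_e$.
\item $\big|\pair{u',u}-\sum_a\pair{\Pi_au',\Pi_au}\big|\lesssim\norm{u'}_S\norm u_S$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $[H,\Pi_b]=W_b+I_b\Pi_b$, and $P_a$ commutes with $H_a$. Hence \eqref{E:Pi} gives
\begin{equation}\label{E:W}
W_a=-P_a\Big(I_a\sum_{b\not>a}\Pi_b+\sum_{b>a}(W_b+I_b\Pi_b)\Big).
\end{equation}
The terms of $I_a$ are the $V_B$ with $B\not\leq a$. For these $a\vee B>a$, so $a\vee B\not\leq b$ when $b\not>a$, and therefore $P_aV_B\Pi_b\in\cF_{a\vee B}$. Likewise $V_B\Pi_b=V_BP_b\Pi_b\in\cF_{b\vee B}$ when $B\not\leq b$. This proves (i) by downward induction, and also shows that $[H,\Pi_b]\in\sum_{e>b}\cF_e$.

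For (ii), write
\[
Y_C=-\sum_{b\not\leq C^*}[H,\Pi_b]-\sum_{a\leq C^*}I_{C^*}\Pi_a .
\]
The first sum has the required form by what was just shown. The second consists of terms $V_B\Pi_a\in\cF_B$ with $B\not\leq C^*$.

For (iii), suppose first that $a$ and $b$ are incomparable. Then $a\vee b$ is strictly greater than both, and $P_bP_a\in\cL_{a\vee b}$, so
\[
|\pair{\Pi_bu',\Pi_au}|\lesssim\theta_{a\vee b}(u')\,\theta_{a\vee b}(u).
\]
For fixed $b$, the second identity in \eqref{E:triangular} shows that the sum of $\pair{\Pi_bu',\Pi_au}$ over $a<b$ is minus the sum over those $a$ which are incomparable with $b$. The terms with $a>b$ are treated symmetrically.
\end{proof}

If $e>a$, some pair satisfies $ij\leq e$ and $ij\not\leq a$. So Lemmas~\ref{L:calculus}(iv) and \ref{L:commutators}(i) give
\begin{equation}\label{E:source}
W_a=P_a\sum_{ij\not\leq a}w_{ij}A_{a,ij},\qquad\norm{A_{a,ij}u}\lesssim\norm u_S .
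\end{equation}

We can now state the result which is carried through the induction.

\begin{thm}\label{T:resolvent}
If $M$ is regular, then $P_M$ has finite rank and its range consists of Schwartz functions. Moreover $R(z)P_M^\perp w$ is $\BUC$ as an operator from $L^2(X)$ to $(L^2(X),\norm\cdot_S)$.
\end{thm}

\section{On the model operators}\label{S:model}

Choose $p$ with $\max(2,d/s)<p<d$. Then $\pair y^{-s}\in L^p(\bbR^d)$, so H\"older's inequality and the free dispersive estimate give
\begin{equation}\label{E:disp}
\sup_{y_1,y_2}\norm{\pair{y-y_1}^{-s}e^{it\Delta_y}\pair{y-y_2}^{-s}}\lesssim\pair t^{-d/p}.
\end{equation}
The right side is integrable. We will use the fact that the Laplace transform of a kernel which is integrable in norm is $\BUC$.

\begin{lem}\label{L:disp}
Let $D$ be a block of $b$, let $i\in D$, and let $j,l\notin D$ lie in different blocks of $b$. Then
\[
\norm{w_{ij}e^{-itH_b}P_Dw_{il}}\lesssim\pair t^{-d/p}.
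\]
\end{lem}

\begin{proof}
Restoring the center of mass does not change the norm. It turns $e^{-itH_b}$ into a product of commuting unitaries $U_G(t)$, $G\in b$, each acting on the particles of one block. The factor for the block of $l$ commutes with $w_{ij}$. Every other factor except $U_D$ commutes with $w_{il}$. It therefore suffices to bound $w_{ij}U_D(t)P_Dw_{il}$, in which $x_j$ and $x_l$ are parameters.

On $\Ran P_D$, the operator $U_D(t)$ is the free evolution of the center of mass $y_D$, multiplied by a phase on each of finitely many Schwartz eigenfunctions. Since $w_{ij}\lesssim\pair{y_D-x_j}^{-s}\pair{x^D}^s$, and similarly for $w_{il}$, the claim follows from \eqref{E:disp}.
\end{proof}

\begin{lem}\label{L:local}
Let $b$ and $e\neq0$ be partitions and let $\delta>0$. Let $\chi\in C_c^\infty(X^e)$ equal $1$ near the origin, and put $\chi_\rho=\chi(x^e/\rho)$.
\begin{enumerate}[\normalfont (i)]
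\item $\sup_{\Imm z\geq\delta}\norm{w_eR_b(z)(1-\chi_\rho)}\to0$ as $\rho\to\infty$.
\item $\norm{wR_b(z)}\to0$ as $|z|\to\infty$ with $\Imm z\geq\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Constants here may depend on $\delta$. Write $H_b=-\Delta+U$ and $R_b=R_b(z)$. For $\kappa\geq1$ let $f_\kappa=f(-\Delta_{X^e}/\kappa^2)$, where $f\in C_c^\infty(\bbR)$ equals $1$ on $[0,1]$.

By the trace theorem, the spectral density of $-\Delta_{X^e}$ at energy $k^2$, multiplied on both sides by $w_e$, has norm $O(1/k)$. After a Fourier transform in $X_e$, this gives $\norm{w_e(1-f_\kappa)R_0(z)}^2\lesssim1/\kappa$. Since $R_b=R_0(1-UR_b)$, we obtain
\[
\norm{w_e(1-f_\kappa)R_b}\lesssim\kappa^{-1/2}.
\]
For $e=1$ and fixed $\kappa$, we also have $\norm{f_\kappa R_b}\lesssim\norm{f_\kappa R_0(z)}\to0$ as $|z|\to\infty$. This proves (ii).

For (i), note that $U$ is Lipschitz, so $\norm{[U,f_\kappa]}\lesssim1/\kappa$. Thus $A=f_\kappa(1-\chi_\rho)$ satisfies $\norm{[H_b,A]}\lesssim1/\kappa+\kappa/\rho$ for $\rho\geq1$. Now
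\[
w_eR_b(1-\chi_\rho)=w_e(1-f_\kappa)R_b(1-\chi_\rho)+w_e[f_\kappa,R_b](1-\chi_\rho)+w_e[R_b,A]+w_eAR_b .
\]
The first three terms are $O(\kappa^{-1/2}+\kappa/\rho)$. The last tends to zero as $\rho\to\infty$, because $w_ef_\kappa$ is compact on $L^2(X^e)$. Let $\rho\to\infty$ and then $\kappa\to\infty$.
\end{proof}

\begin{lem}\label{L:free}
Let $a$ be proper, and let $ij\not\leq a$ and $kl\not\leq a$.
\begin{enumerate}[\normalfont (i)]
\item $\int_\bbR\norm{w_{ij}e^{-itH_a}P_a\psi}^2\,dt\lesssim\norm\psi^2$.
\item $wR_a(z)P_aw_{kl}$ extends to a norm continuous function on $\overline{\bbC_+}$ which has compact values and vanishes at infinity.
\item $w_{ij}R_a(z)P_aw_{kl}$ is bounded on $\bbC_+$ and extends weakly continuously to $\overline{\bbC_+}$.
\end{enumerate}
\end{lem}

\begin{proof}
As in Lemma~\ref{L:disp}, we may replace $H_a$ by $-\Delta_{X_a}$, and $w_{ij}$ and $w_{kl}$ by $\pair y^{-s}$ and $\pair{y'}^{-s}$. Here $y$ and $y'$ are the differences of the centers of mass of the corresponding pairs of blocks.

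If the two pairs of blocks coincide, \eqref{E:disp} shows that $w_{ij}e^{-itH_a}P_aw_{kl}$ is integrable in norm. This gives (i) by the $TT^*$ argument. Since $w\leq w_{kl}$, it also shows that the function in (ii) is $\BUC$. That function is compact for $z\in\bbC_+$, and it vanishes at infinity by uniform continuity and Lemma~\ref{L:local}(ii).

For the bound in (iii), the kernel is integrable if the pairs of blocks coincide, and also, by Lemma~\ref{L:disp}, if they share one block. If they are disjoint, then $y$ and $y'$ are orthogonal variables. Let $\Delta_1$ be the part of $\Delta=\Delta_{X_a}$ in the variable $y$, and put $\Delta_2=\Delta-\Delta_1$. Then
\[
\big|\pair{h',\pair y^{-s}e^{it\Delta}\pair{y'}^{-s}h}\big|
\leq\norm{\pair{y'}^{-s}e^{-it\Delta_2}h'}\,\norm{\pair y^{-s}e^{it\Delta_1}h}.
\]
The integral of this over $t$ is $\lesssim\norm{h'}\norm h$, by the argument for (i). Finally, weak continuity holds against $h'\in C_c^\infty(X)$ by (ii), and hence in general.
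\end{proof}

The next result concerns a cluster $C$ which breaks up. The particles outside $C$ interact fully with each other, and nothing is used about their evolution except that it is unitary.

\begin{prop}\label{P:key}
For $C\subsetneq M$ with $|C|\geq2$, put
\[
K_C(z)=w_CP_C^\perp R_{C^*}(z).
\]
Then $K_C(z)w_e$ is $\BUC$ for every $e\not\leq C^*$.
\end{prop}

\begin{proof}
There are $i\in C$ and $j\notin C$ with $ij\leq e$. All our operators commute with complex conjugation, so after transposing it suffices to show that $w_{ij}R_{C^*}(z)P_C^\perp w_C$ is $\BUC$.

We first work in $L^2(X^C)$, with the $\Pi_b$, $\cF_e$ and $\norm\cdot_S$ of the system $C$, and decompose according to the cluster in which $i$ is bound. For $i\in D\subsetneq C$ define, by downward recursion,
\[
\Theta_D=P_D\Xi_D,\qquad\Xi_D=1-\sum_{D\subsetneq D'\subsetneq C}\Theta_{D'} .
\]
Then $\sum_D\Theta_D=1$. Let $b(i)$ be the block of $b$ containing $i$. We claim that, modulo $\cF_0$,
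\begin{equation}\label{E:Theta}
\Xi_D\equiv\sum_{b(i)\not\supsetneq D}\Pi_b,\qquad\Theta_D\equiv\sum_{b(i)=D}\Pi_b .
\end{equation}
The first relation follows from the second for larger sets. It implies the second for $D$, because $P_D\Pi_b=\Pi_b$ if $b(i)=D$, while $P_D\Pi_b\in\cF_0$ if $D\not\subset b(i)$. So the claim holds by downward induction.

Let $J_D$ be the sum of those $V_B$, $B\subset C$, for which $B$ meets both $D$ and $C\setminus D$. Put $W'_D=(H^C-J_D)\Theta_D-\Theta_DH^C$. As in \eqref{E:W},
\[
W'_D=-P_D\Big(J_D\Xi_D+\sum_{D'\supsetneq D}\big(W'_{D'}+J_{D'}P_{D'}\Xi_{D'}\big)\Big).
\]
For $V_B$ a term of $J_D$, both $P_DV_B$ and $V_BP_D$ lie in $\cL_{D\cup B}$, and $D\cup B\leq b$ only if $b(i)\supsetneq D$. By \eqref{E:Theta}, both $P_DV_B\Xi_D$ and $V_BP_D\Xi_D$ therefore lie in $\cF_{D\cup B}$. Downward induction and Lemma~\ref{L:calculus}(iv) give
\[
W'_D=P_D\sum_{l\in C\setminus D}w_{il}A_{D,l},\qquad\norm{A_{D,l}u}\lesssim\norm u_S .
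\]
By Theorem~\ref{T:resolvent} for $C$, the function $A_{D,l}(H^C-z)^{-1}P_C^\perp w_C$ is $\BUC$.

Now return to $L^2(X)=L^2(X^C)\otimes L^2(X_C)$, where $H_{C^*}=H^C\otimes1+1\otimes H'$ with $H'$ self-adjoint. Diagonalizing $H'$ shows that $A_{D,l}R_{C^*}(z)P_C^\perp w_C$ is $\BUC$ as well. Let $\varphi=R_{C^*}(z)P_C^\perp w_Cg$, and let $b=\{D,C\setminus D,M\setminus C\}$. Then
\[
(H_b-z)\Theta_D\varphi=\Theta_DP_C^\perp w_Cg+W'_D\varphi=P_D\sum_{l\in C\setminus D}w_{il}\,h_{D,l}(z)g,
\]
where the $h_{D,l}$ are $\BUC$. For the first term we have used $w_C\leq w_{il}$ and $\Theta_DP_C^\perp\in\cL_0$. Hence
\[
w_{ij}\varphi=\sum_{D,l}\big(w_{ij}R_b(z)P_Dw_{il}\big)h_{D,l}(z)g,
\]
and the factors in parentheses are $\BUC$ by Lemma~\ref{L:disp}.
\end{proof}

\section{Induction over boundary faces}\label{S:faces}

For $C\subsetneq M$ with $|C|\geq2$, and any $u\in L^2(X)$, put
\[
D_C(z)u=w_CP_C^\perp\Lambda_Cu-K_C(z)Y_Cu .
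\]
If $u=R(z)f$, then $(H_{C^*}-z)\Lambda_Cu=\Lambda_Cf+Y_Cu$, and so
\begin{equation}\label{E:defect}
D_C(z)u=K_C(z)\Lambda_Cf .
\end{equation}
This expression involves only the data and a model operator.

\begin{thm}\label{T:apriori}
For all $u\in L^2(X)$ and $z\in\bbC_+$,
\[
\norm u_S\lesssim\sum_C\norm{D_C(z)u}+\norm{wu}.
\]
\end{thm}

\begin{proof}
Write $\mathcal D$ for the sum on the right, and $u_a=\Pi_au$. Fix $e\neq0,1$ and put $\theta_{>e}=\sum_{e'>e}\theta_{e'}(u)$. Below, $C$ runs over the blocks of $e$ with $|C|\geq2$; for these $e\leq C^*$.

We first show that
\begin{equation}\label{E:step1}
\theta_e(u)\lesssim\sum_C\norm{w_eP_C^\perp\Lambda_Cu}+\theta_{>e}.
\end{equation}
Write $v\equiv v'$ if $\norm{w_e(v-v')}\lesssim\theta_{>e}$. This relation is preserved by $\cL_0$. By Lemma~\ref{L:calculus}(iii), $u_b\equiv0$ whenever $b$ is incomparable with $e$.

Put $v=\sum_{a<e}u_a$. If $e\leq a\leq C^*$, then $C$ is a block of $a$, so $P_C^\perp u_a=0$. Thus $P_C^\perp\Lambda_Cu\equiv P_C^\perp v$. The second identity in \eqref{E:triangular} gives $P_ev\equiv0$. If $C_1,C_2,\ldots$ are the blocks of $e$, then
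\[
1-P_e=\sum_kP_{C_1}\cdots P_{C_{k-1}}P_{C_k}^\perp ,
\]
so $\norm{w_ev}$ is bounded by the right side of \eqref{E:step1}. For $c<e$, the first identity in \eqref{E:triangular} gives
\[
u_c\equiv P_c\Big(v-\sum_{c<b<e}u_b\Big).
\]
Downward induction on $c$ now proves \eqref{E:step1}.

Next we estimate the terms on the right of \eqref{E:step1}. Since $w_e\leq w_C$,
\[
\norm{w_eP_C^\perp\Lambda_Cu}\leq\norm{D_C(z)u}+\norm{w_eP_C^\perp R_{C^*}(z)Y_Cu}.
\]
With $\chi_\rho$ as in Lemma~\ref{L:local}, split the resolvent as
\[
R_{C^*}(z)=\big(R_{C^*}(z)-R_{C^*}(z+i\delta)\big)+R_{C^*}(z+i\delta)(1-\chi_\rho)+R_{C^*}(z+i\delta)\chi_\rho .
\]
Let $\epsilon>0$. By Lemmas~\ref{L:calculus}(iv) and \ref{L:commutators}(ii), $Y_Cu$ is a finite sum of terms $w_{e'}h$ with $e'\not\leq C^*$ and $\norm h\lesssim\norm u_S$. Proposition~\ref{P:key} allows us to choose $\delta$ so that the first piece contributes at most $\epsilon\norm u_S$. By Lemma~\ref{L:local}(i) we can then choose $\rho$ so that the second piece does the same. Both choices are independent of $z$.

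For the third piece we have $\chi_\rho\in\cL_e$, so
\[
\chi_\rho Y_C\in\sum_{e'\not\leq C^*}\cF_{e\vee e'}.
\]
Here $e\vee e'>e$, because $e\leq C^*$. The third piece therefore contributes at most a multiple of $\theta_{>e}$. Altogether,
\begin{equation}\label{E:step2}
\theta_e(u)\leq c_0\big(\mathcal D+\epsilon\norm u_S\big)+c_\epsilon\theta_{>e},
\end{equation}
with $c_0$ independent of $\epsilon$.

Let $T_n$ be the sum of the $\theta_e(u)$ over partitions with at most $N-n$ blocks. These numbers are finite, $T_1=\norm u_S$, and $T_{N-1}=\theta_1(u)\lesssim\norm{wu}$. Suppose that $T_1\lesssim\mathcal D+T_n$ for some $n<N-1$, as is trivially true for $n=1$. Apply \eqref{E:step2} to the partitions with $N-n$ blocks, taking $\epsilon$ small compared with the constant already obtained. The term $\epsilon T_1$ is absorbed, and $T_1\lesssim\mathcal D+T_{n+1}$. The theorem follows on reaching $n=N-1$.
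\end{proof}

\begin{cor}\label{C:difference}
There is a bounded function $\omega$, with $\omega(r)\to0$ as $r\to0$, such that the functions $u_k=R(z_k)wg_k$, $k=1,2$, satisfy
\begin{align*}
\norm{u_k}_S&\lesssim\norm{g_k}+\norm{wu_k},\\
\norm{u_1-u_2}_S&\lesssim\norm{g_1-g_2}+\norm{w(u_1-u_2)}+\omega(|z_1-z_2|)\big(\norm{g_2}+\norm{u_2}_S\big).
\end{align*}
\end{cor}

\begin{proof}
The operator $w^{-1}\Lambda_Cw$ is bounded. So the first estimate follows from Theorem~\ref{T:apriori}, \eqref{E:defect}, and Proposition~\ref{P:key} with $e=1$. For the second, apply the same results to
\[
D_C(z_1)(u_1-u_2)=K_C(z_1)\Lambda_Cw(g_1-g_2)+\big(K_C(z_1)-K_C(z_2)\big)\big(\Lambda_Cwg_2+Y_Cu_2\big).\qedhere
\]
\end{proof}

\section{Thresholds}\label{S:thresholds}

It remains to control the interior term $\norm{wu}$. We compare $H$ with an operator for which this term is bounded automatically. For $z\in\bbC_+$ put
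\[
G(z)=(H-iw^2-z)^{-1},\qquad\Phi(z)=wG(z)w .
\]

\begin{prop}\label{P:continuity}
The function $\Phi$ extends to a norm continuous function on $\overline{\bbC_+}$ which has compact values and vanishes at infinity.
\end{prop}

\begin{proof}
Let $u=G(z)wg$. Pairing the equation with $u$ and taking imaginary parts gives $\norm{wu}\leq\norm g$. Since $u=R(z)w\tilde g$ with $\tilde g=g+iwu$, Corollary~\ref{C:difference} gives $\norm u_S\lesssim\norm g$. Next, $(H_a-z)\Pi_au=\Pi_aw\tilde g+W_au$. By \eqref{E:source},
\begin{equation}\label{E:LS}
\Pi_au=\sum_{kl\not\leq a}R_a(z)P_aw_{kl}h_{a,kl},
\end{equation}
where $h_{a,kl}$ is a linear function of $(\tilde g,u)$, independent of $z$, with $\norm{h_{a,kl}}\lesssim\norm{\tilde g}+\norm u_S$.

By Lemma~\ref{L:free}(ii), it follows that $\norm{\Phi(z)}\to0$ at infinity, and that the $\Phi(z)$ all map the unit ball into one compact set. The same is true of the adjoints, since $\Phi(z)^*g=\overline{\Phi(z)\bar g}$. Hence $\Phi$ is a uniform limit of functions $Q\Phi Q$, where $Q$ is a projection of finite rank. It therefore suffices to prove that $\Phi$ extends weakly continuously.

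Fix $g$ and $g'$, and let $z_n,z_n'\in\bbC_+$ tend to the same real limit. Put
\[
u_n=G(z_n)wg,\qquad u_n'=G(z_n')^*wg' .
\]
After passing to a subsequence, $wu_n$ converges in $L^2$, and hence so does $\tilde g_n=g+iwu_n$. By Corollary~\ref{C:difference}, $u_n$ is Cauchy in $\norm\cdot_S$. So the functions $h^n_{a,kl}$ in \eqref{E:LS} converge in $L^2$. By complex conjugation, the same holds for $u_n'$, with $R_a(\bar z_n')$ in place of $R_a(z_n)$ and with convergent functions $h'^n_{a,ij}$.

The resolvent identity and Lemma~\ref{L:commutators}(iii) now give
\begin{align*}
\pair{g',(\Phi(z_n)-\Phi(z_n'))g}
&=(z_n-z_n')\pair{u_n',u_n}\\
&=(z_n-z_n')\sum_a\pair{\Pi_au_n',\Pi_au_n}+o(1)\\
&=\sum_{a,ij,kl}\big\langle h'^n_{a,ij},\,w_{ij}\big(R_a(z_n)-R_a(z_n')\big)P_aw_{kl}h^n_{a,kl}\big\rangle+o(1).
\end{align*}
This tends to zero by Lemma~\ref{L:free}(iii). Every pair of sequences has such a subsequence, so $\Phi$ has a weak limit at each real point.
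\end{proof}

\begin{thm}\label{T:thresholds}
\mbox{}
\begin{enumerate}[\normalfont (i)]
\item A number $\lambda$ is a regular point of $H$ if and only if $1+i\Phi(\lambda)$ is invertible. The set $Z$ of the remaining points is compact, and consists of the eigenvalues and the resonances. The function $wR(z)w$ extends norm continuously to $\overline{\bbC_+}\setminus Z$ and vanishes at infinity.
\item The operator $H+\kappa w^2$ is regular for all real $\kappa$ outside a discrete set.
\end{enumerate}
\end{thm}

\begin{proof}
For real $\kappa$, put $F_\kappa(z)=w(H+\kappa w^2-z)^{-1}w$. The resolvent identity gives
\begin{equation}\label{E:BS}
\big(1+(i+\kappa)\Phi(z)\big)F_\kappa(z)=\Phi(z),\qquad\big(1+i\Phi(z)\big)^{-1}=1-iF_0(z).
\end{equation}
If $F_0$ is bounded along some sequence tending to $\lambda$, then $1+i\Phi(\lambda)$ is a norm limit of operators with uniformly bounded inverses, so it is invertible. Conversely, if it is invertible, then $F_0$ extends continuously near $\lambda$.

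By Proposition~\ref{P:continuity}, $Z$ is compact and $F_0$ vanishes at infinity. Eigenvalues belong to $Z$ because $w$ is injective, and by (B) any other point of $Z$ is a threshold. This proves (i).

Adding $\kappa w^2$ preserves \eqref{E:H}, and it changes neither the proper subsystems nor the thresholds. For each of the finitely many thresholds $\tau$, the operator $\Phi(\tau)$ is compact. So $1+(i+\kappa)\Phi(\tau)$ is invertible for $\kappa$ outside a discrete set. For such $\kappa$, \eqref{E:BS} shows that $F_\kappa$ is bounded near $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:resolvent}]
If $M$ is regular, the compact set $Z$ contains no threshold. By (A), it consists of finitely many eigenvalues of finite multiplicity, with Schwartz eigenfunctions.

The function $wR(z)P_M^\perp w$ extends continuously to $\overline{\bbC_+}\setminus Z$ by Theorem~\ref{T:thresholds}(i), and to the points of $Z$ by (B). It vanishes at infinity, so it is $\BUC$. Now apply Corollary~\ref{C:difference} with $g_1=g_2=w^{-1}P_M^\perp wg$.

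For $N=2$ the assumption on proper subsets is empty, so the induction is complete.
\end{proof}

\begin{rmk}
Starting from any system \eqref{E:H}, replace $V_C$ by $V_C+\kappa_Cw_C^2$ in order of increasing $|C|$. By Theorem~\ref{T:thresholds}(ii), the result is regular provided that each $\kappa_C$ avoids a discrete set, which depends on the previous choices. In particular the $\kappa_C$ may be taken arbitrarily small.
\end{rmk}

\section{Estimates for the evolution}\label{S:evolution}

For a channel $\alpha$ with partition $a$, let $L_\alpha\psi\in L^2(X_a)$ be the inner product of $\phi_\alpha$ with $\Pi_a\psi$ in the variables $x^a$. There are finitely many channels, and $\psi=\sum_\alpha\phi_\alpha\otimes L_\alpha\psi$ because $\sum_a\Pi_a=1$.

\begin{thm}\label{T:main}
Let every proper subset of $M$ be regular. Suppose either that $M$ is regular and $P_M\psi=0$, or that $\psi\in\Ran\mathbf 1_I(H)$ for a fixed closed set $I$ of regular points. Put $u(t)=e^{-itH}\psi$ and $v_\alpha=L_\alpha u$.
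\begin{enumerate}[\normalfont (i)]
\item $\int_\bbR\norm{u(t)}_S^2\,dt\lesssim\norm\psi^2$. In particular, for any two clusters $A\neq B$ of $\alpha$,
\[
\norm{\pair{y_A-y_B}^{-s}v_\alpha}_{L^2(\bbR\times X_\alpha)}\lesssim\norm\psi .
\]
\item If $2<q\leq\infty$ and $2/q+n_\alpha/r=n_\alpha/2$, then $\norm{v_\alpha}_{L^q(\bbR;L^r(X_\alpha))}\lesssim\norm\psi$.
\item For each proper $a$, $e^{itH_a}\Pi_au(t)$ converges in $L^2$ as $t\to\pm\infty$.
\end{enumerate}
\end{thm}

\begin{proof}
We use Kato's theorem: if $K$ is self-adjoint and $A(K-z)^{-1}A^*$ is bounded for $z\in\bbC_+$ with $\operatorname{Re}z\in I$, then
\[
\int_\bbR\norm{Ae^{-itK}\mathbf 1_I(K)\psi}^2\,dt\lesssim\norm\psi^2
\]
\cite{Ka}, \cite[\S XIII.7]{ReS}. Together with Theorems~\ref{T:resolvent} and \ref{T:thresholds}(i), it gives $\norm{wu}_{L^2(\bbR\times X)}\lesssim\norm\psi$ under either hypothesis. Applied to the subsystem $C$, it gives the same bound for $w_CP_C^\perp e^{-itH_{C^*}}\Lambda_C\psi$, since the evolution in the variables $X_C$ is unitary and commutes with $w_CP_C^\perp$.

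By Theorem~\ref{T:apriori} and \eqref{E:defect},
\[
\norm{R(z)\psi}_S^2\lesssim\sum_C\norm{K_C(z)\Lambda_C\psi}^2+\norm{wR(z)\psi}^2 .
\]
Integrate along $\Imm z=\epsilon$ and apply Plancherel's theorem to each term. This gives
\[
\int_0^\infty e^{-2\epsilon t}\norm{u(t)}_S^2\,dt\lesssim\norm\psi^2
\]
uniformly in $\epsilon$. Let $\epsilon\to0$, and treat negative times by complex conjugation. This proves the first estimate in (i). The second follows from Lemma~\ref{L:calculus}(iii), applied to a pair $i\in A$, $j\in B$, and the rapid decay of $\phi_\alpha$.

By \eqref{E:source} and Duhamel's formula,
\[
\Pi_au(t)=e^{-itH_a}\Pi_a\psi+i\sum_{kl\not\leq a}\int_0^te^{-i(t-t')H_a}P_aw_{kl}h_{kl}(t')\,dt',
\]
where $\norm{h_{kl}}_{L^2(\bbR\times X)}\lesssim\norm\psi$ by (i). The dual of Lemma~\ref{L:free}(i) states that
\[
\Big\lVert\int e^{it'H_a}P_aw_{kl}h(t')\,dt'\Big\rVert\lesssim\norm h_{L^2(\bbR\times X)},
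\]
and this proves (iii).

On the component of $\phi_\alpha$, the operator $e^{-itH_a}$ is $e^{it\Delta_{X_a}}$ times a phase. The free Strichartz estimates \cite{KT} therefore give (ii) for the first term, and also for the integral if it is taken over a whole half line. Since $q>2$, the Christ--Kiselev lemma \cite{CK} allows the integral to be restricted to the interval between $0$ and $t$.
\end{proof}

\begin{rmk}
The same proof transfers to $v_\alpha$ any estimate for the free evolution from $L^2(X_\alpha)$ to $L^q(\bbR;Y)$, where $q>2$ and $Y$ is a Banach space. This includes the mixed norm estimates of \cite{Ho} with $q>2$. Part (iii) recovers asymptotic completeness for regular systems.

For three particles with pair interactions, the assumption on proper subsets says only that zero is neither an eigenvalue nor a resonance of any pair. The estimates then hold on every closed set of energies which contains no threshold and no eigenvalue.
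\end{rmk}

\section{An application}\label{S:appl}

When the particles cannot bind, both the spectral hypothesis and the decomposition into channels disappear. No smallness or repulsivity is required.

\begin{thm}\label{T:positive}
Let $H$ satisfy \eqref{E:H}, and suppose that $H\geq-\epsilon\Delta$ for some $\epsilon>0$. Then $H$ is regular. With $n=d(N-1)$, every $\psi\in L^2(X)$ satisfies
\[
\sum_{i<j}\norm{\pair{x_i-x_j}^{-s}e^{-itH}\psi}_{L^2(\bbR\times X)}+\norm{e^{-itH}\psi}_{L^q(\bbR;L^r(X))}\lesssim\norm\psi
\]
whenever $2<q\leq\infty$ and $2/q+n/r=n/2$.
\end{thm}

\begin{proof}
Let $C\subsetneq M$ with $|C|\geq2$. Choose $\chi\in C_c^\infty(X_C)$, $\chi\neq0$, supported away from the proper subspaces $X_B\cap X_C$, $B\not\subset C$. Test the hypothesis on $\varphi(x^C)\chi(x_C/\rho)$, where $\varphi\in C_c^\infty(X^C)$ and $x_C=x-x^C$. Normalizing and letting $\rho\to\infty$ gives $H^C\geq-\epsilon\Delta$.

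Thus no $H^C$ with $|C|\geq2$, including $H$ itself, has an eigenvalue in $(-\infty,0]$. By (A), none has a positive eigenvalue either. The only threshold of each $H^C$ is therefore zero. For $\delta>0$,
\[
0\leq w_C(H^C+\delta)^{-1}w_C\leq\epsilon^{-1}w_C(-\Delta)^{-1}w_C,
\]
and the right side is bounded by Hardy's inequality. The resolvents at $-\delta$ and $-\delta+i\delta^2$ differ by at most $1$ in norm, so zero is a regular point.

Hence $H$ is regular, $P_M=0$ and $\Pi_0=1$. The estimates are now those of Theorem~\ref{T:main}.
\end{proof}

\end{document}
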